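\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}\noindent\textit{\theequation\ #1}\ }

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\frM}{\mathfrak{M}}
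\newcommand{\frF}{\mathfrak{F}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{\textbf{The quantum cohomology of the moduli\\ of parabolic bundles on a curve}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give generators and relations for the big quantum cohomology of the moduli space of stable parabolic bundles on a smooth projective curve, in any rank and genus, for flags of any type and all generic weights. At a distinguished value of the bulk parameter, the relations express the group law of the periodic Toda lattice, with one copy of the lattice for each marked point. The weights enter only as the valuations of the coupling constants. As an application, we identify the multiplicative Horn problem with the tropicalisation of this group law.
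\end{abstract}

\section*{Introduction}

Let $M$ be the moduli space of stable parabolic bundles of rank $r$ on a smooth projective curve $\Sigma$ of genus $g$ with $n$ marked points. The flags may be of any type, and the weights need only be generic; thus $M$ is smooth and projective, but usually not Fano. We find a presentation of the big quantum cohomology ring of $M$ (Theorem~\ref{main}). At one value of the bulk parameter, which gives the small quantum product when the weights are close to the anticanonical ones, we write the relations in closed form (Theorem~\ref{explicit}).

Teleman and Woodward \cite{tw} showed that indices over the stack of bundles are governed by the solutions of a system of equations on the maximal torus, and that Atiyah--Bott classes deform these equations. Rational curves in $M$ are bundles on $\Sigma\times\bP^1$, and since \cite{bjsv} one has expected quantum cohomology to be governed in a similar way by four-dimensional gauge theory, whose integrable system is the periodic Toda lattice \cite{gkmmm}. Our answer takes this form. Each marked point carries a periodic recurrence
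\[
\psi_{i+1}+q_{i-1}\psi_{i-1}=P_i(x)\psi_i ,
\]
where the $P_i$ deform the Chern polynomials of the graded pieces of the flag and the $q_i$ are Novikov parameters. The relations force all $n$ recurrences to have the same spectral curve. Where that curve is smooth, they say that the $n$ eigenvector line bundles have trivial tensor product, with a trivialisation of prescribed degree and norm (Corollary~\ref{smooth}). The equations do not involve the weights. These are read off from the valuations of the $q_i$, and the spectrum of quantum cohomology consists of the \emph{integral} solutions. One system of equations therefore serves all chambers.

The relations in ordinary cohomology were found by Earl and Kirwan \cite{ek}. Mu\~noz \cite{mun} computed the small quantum ring for $r=2$, $n=0$. In rank two with marked points, Street \cite{str}, Xie--Zhang \cite{xz} and Kronheimer--Mrowka \cite{km} studied the instanton homology which is expected to match the small quantum ring for traceless holonomies. In rank three, with $n=0$, part of the instanton spectrum is found in \cite{dis}. Toda lattices entered quantum cohomology through flag varieties \cite{gk}, and the periodic one appears in the count of parabolic instantons \cite{brav}. The first family of our relations is a form of Nekrasov's Dyson--Schwinger equations \cite{nek}.

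As in \cite{tw}, the proof rests on a Hecke symmetry which is only visible once unstable objects are admitted. We count sheaves on $\Sigma\times\bP^1$, viewed as quasimaps \cite{ckm,nes}, and modify them along a fibre $\Sigma\times\{0\}$. This exchanges a subsheaf of the fibre with its quotient, and makes the count a twisted trace on the cohomological Hall algebra of the curve. That such modifications should generate the relations in a quotient is the idea of the quantum GIT conjecture of Pomerleano and Teleman \cite{pt}; see also \cite{gon}. We pass from quasimaps to stable maps by adapting Woodward's quantum Kirwan map \cite{wood,gsw}, whose construction does not cover our stack. Lastly, we reduce the relations to those coming from line bundles and points, and sum the contributions of torsion sheaves. This last step produces the spectral curve.

The results have limits. We treat only the group $\mathrm{GL}(r)$, since coherent sheaves are essential to the method. We determine the ring, but give no closed formula for the quantum Kirwan map, nor for the bulk parameter outside the monotone case.

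In \S\ref{taut} we introduce the tautological classes and the Hall product, and in \S\ref{state} we state the two theorems. The first is proved in \S\ref{hecke} and \S\ref{adiab}, the second in \S\ref{abel}. Section~\ref{toda} translates the relations into the language of the Toda lattice and applies them to the Horn problem. The appendix proves the facts we need about the ordinary cohomology of stacks of sheaves.

\medskip\noindent\textit{Notation.}
Cohomology has complex coefficients, $\deg$ is half the cohomological degree, and Koszul signs are understood. We write $e^x$ for a line bundle with Chern class $x$. If $V$ is a perfect complex of rank $k$, then $\Eul(Ve^x)=\sum_i c_i(V)x^{k-i}$. For a Laurent series in $x^{-1}$, $\Res$ is the coefficient of $x^{-1}$, $[\ ]_-$ is the part with negative exponents, and a prime denotes $d/dx$. We expand $(x-z)^{-1}$ in powers of $x^{-1}$. The point class of $\Sigma$ is $\omega$, and we assume that $c:=2g-2+n\ge0$.

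\section{Tautological classes}\label{taut}

This section fixes our conventions for parabolic sheaves and records the push-forward formulae used later.

\para{Sheaves on the orbifold.}
Let $\pi:\cC\to\Sigma$ be the root stack with a point $\tilde p_a$ of order $N_a\ge2$ over each marked point $p_a$. Vector bundles on $\cC$ are bundles on $\Sigma$ with an $N_a$-step flag at $p_a$. The canonical bundle is $K=\pi^*K_\Sigma(\sum p_a)\otimes\cO(-\sum\tilde p_a)$. The simple sheaves are the $\cO_y$, for unmarked $y$, and
\[
S_{a,i}=\cO(-i\tilde p_a)|_{\tilde p_a}\quad(i\in\bZ/N_a),\qquad\text{with}\quad S_{a,i}\otimes K=S_{a,i+1}.
\]
We drop the index $a$ when only one point is involved. The numerical Grothendieck group $\Gamma$ carries the unimodular Euler form $\chi$, and $\cO_y$ has class $\delta=\sum_iS_{a,i}$. The \emph{multiplicities} of $\alpha\in\Gamma$ are $m_{a,i}(\alpha)=\chi(\alpha,S_{a,i})=-\chi(S_{a,i-1},\alpha)$. They add up to the rank at each point, and
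\begin{equation}\label{euler}
\chi(\alpha,\alpha)=(1-g)(\rk\alpha)^2-\tfrac12\sum\nolimits_a\Bigl((\rk\alpha)^2-\sum\nolimits_im_{a,i}(\alpha)^2\Bigr).
\end{equation}
A line bundle $L$ has \emph{type} $(j_a)$ if $L|_{\tilde p_a}=S_{a,j_a}$. Then $[L\otimes K]=[L]+c\delta-\sum_aS_{a,j_a}$.

Coherent sheaves of class $\alpha$ form a smooth, connected stack $\frM_\alpha$. We write $H_\alpha$ for its cohomology and $E$ for the universal sheaf.

\para{Stability.}\label{stab}
Fix a class $\gamma$ of rank $r\ge2$ with positive multiplicities $m_{a,i}$. Rational parabolic weights amount to a homomorphism $\theta:\Gamma\to\bZ$ which kills $\gamma$ and is positive on simple sheaves; the gaps between consecutive weights are $\theta(S_{a,i})/\theta(\delta)$. A sheaf of class $\gamma$ is stable if $\theta<0$ on its proper non-zero subsheaves. Write $\theta=\chi(\xi,\cdot)$. By \cite[Theorem B]{dhmt}, the semi-stable bundles have a projective moduli space $M$, on which $\Theta=\det\RHom(\xi,E)^{-1}$ is ample.

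We assume that $\theta$ is \emph{generic}: $\theta(\alpha)\ne0$ whenever $\alpha$ and $\gamma-\alpha$ are classes of non-zero bundles. Then semi-stable bundles are stable, $M$ is smooth and $\gamma$ is primitive. Choose $\eta$ with $\chi(\eta,\gamma)=1$. The line bundle $\ell=\det\RHom(\eta,E)$ splits $\frM_\gamma$ as $\frX\times B\Gm$, where $\frX$ classifies sheaves with a trivialisation of $\ell$ and contains $M$ as an open subscheme. The ring $H:=H^*(\frX)$ is both a subring of $H_\gamma$ and its quotient by $c_1(\ell)$.

\para{Generating series.}
For a sheaf $W$ on $\cC$, or a family of sheaves, set
\[
Y_W(x)=\Eul\bigl(\RHom(E,We^x)\bigr).
\]
We add a superscript, as in $Y^T_W$, when another sheaf replaces $E$. Serre duality gives
\begin{equation}\label{serre}
\Eul\bigl(\RHom(We^x,E)\bigr)^{-1}=(-1)^{\chi(W,E)}\,Y_{W\otimes K}(x).
\end{equation}
Write $Y_{a,i}$ for the series of $S_{a,i}$, and $\bY$ for that of the family $\pi^*\cO_y$, $y\in\Sigma$. The coefficients of $\bY$ lie in $H^*(\Sigma)\otimes H_\alpha$. Its restriction to a point of $\Sigma$ is $Y=\prod_iY_{a,i}$, for every $a$. The functor $\pi^*$ has an exact left adjoint $\pi_!$, and $\bY$ is the Chern series of the dual of $\pi_!E$. By Riemann--Roch, $\bY$ and the $Y_{a,i}$ determine every $Y_W$.

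If $\alpha$ is the class of a line bundle, we denote by $J_\alpha$ the corresponding Picard variety of $\cC$ and by $L$ the Poincar\'e bundle, normalised at an unmarked point. The determinant retracts $\frM_\alpha$ onto the open substack $J_\alpha\times B\Gm$, whose universal bundle is $Le^x$; so $H^*(J_\alpha)[x]\subset H_\alpha$. Likewise, $\pi_!$ retracts $\frM_\delta$ onto the open substack $\Sigma\times B\Gm$ of sheaves $\pi^*\cO_ye^z$; so $H^*(\Sigma)[z]\subset H_\delta$. Finally, $H_{S_i}=\bC[z]$.

\begin{proposition}\label{free}
Each $H_\alpha$ is generated by the K\"unneth components of the coefficients of $\bY$ and by the coefficients of the $Y_{a,i}$ with $i\neq0$. If $\rk\alpha>0$, those of positive degree generate it freely.
\end{proposition}

\para{The Hall product.}
The stack $\frF_{\alpha,\beta}$ of exact sequences $0\to A\to E\to B\to0$, with $A$ and $B$ of classes $\alpha$ and $\beta$, is smooth and has cohomology $H_\alpha\otimes H_\beta$. It is a relative Quot scheme over $\frM_{\alpha+\beta}$, with relative tangent complex $\RHom(A,B)$. Push-forward defines an associative product $*$ of degree $-\chi(\alpha,\beta)$, as in \cite{ks}. For $f\in H_\alpha\otimes H_\beta$, let $\sub_\alpha(f)$ and $\quo_\alpha(f)$ be its push-forwards from $\frF_{\alpha,\beta}$ and from $\frF_{\beta,\alpha}$. Both maps are $H_{\alpha+\beta}$-linear. We identify $f\in H_\alpha$ with $f\otimes1$.

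\begin{proposition}\label{span}
\begin{enumerate}\itemsep0ex
\item[(i)] The restriction $H\to H^*(M)$ is onto. Its kernel is spanned by the images of the $H_\alpha*H_{\gamma-\alpha}$ with $\theta(\alpha)>0$.
\item[(ii)] If $\rk\alpha>0$, the classes in $H_\alpha$ which vanish on the substack of vector bundles are spanned by the $H_\tau*H_{\alpha-\tau}$, for non-zero torsion classes $\tau$.
\item[(iii)] $H_\delta$ is spanned by $H^*(\Sigma)[z]$ and by the $H_{\delta-S_{a,i}}*H_{S_{a,i}}$.
\item[(iv)] If $\rk\alpha\ge2$, then $H_\alpha=H_{\alpha'}*H_{\alpha-\alpha'}$ for some $\alpha'$ of rank one. If $\alpha$ is a torsion class other than $0$, $\delta$ and the $S_{a,i}$, the same holds with $\alpha'$ and $\alpha-\alpha'$ non-zero torsion classes.
\end{enumerate}
\end{proposition}
\noindent Both propositions are proved in the appendix.

\para{Residues.}\label{residues}
Let $V$ be a perfect complex in degrees $0,1$. The space of lines in $H^0(V)$ is cut out of a projective bundle by a section of a vector bundle. If $x$ is its hyperplane class, the integral of $f(x)$ against its virtual class is $\Res f(x)/\Eul(Ve^x)$. When the space has the expected dimension, the virtual class is the fundamental class.

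Non-zero maps to or from a simple sheaf are surjective or injective, respectively. Using \eqref{serre}, we find on any $\frM_\alpha$ that
\begin{equation}\label{simple}
\begin{gathered}
\quo_{S_i}\Bigl(\frac1{x-z}\Bigr)=\Bigl[\frac1{Y_i}\Bigr]_-,\qquad
\quo_\delta\Bigl(\frac\omega{x-z}\Bigr)=\Bigl[\frac1Y\Bigr]_-,\\
\sub_{S_i}\Bigl(\frac1{x-z}\Bigr)=-(-1)^{m_{i+1}(\alpha)}\,[Y_{i+1}]_- .
\end{gathered}
\end{equation}

\para{Localisation.}
Let $W$ be a sheaf, or a family of sheaves over a smooth base, scaled by $\Gm$ with equivariant parameter $u$. The integral of $f\in H_\alpha$ over the relative Quot scheme of subsheaves of $E\oplus We^u$ is a polynomial in $u$. The fixed subsheaves are the sums of an $A'\subset E$ and an $A''\subset We^u$. By virtual localisation \cite{gp} (compare \cite{lat}),
\begin{equation}\label{local}
\sum\int_{A',A''}\frac{f(A'\oplus A'')}{\Eul\RHom(A',We^u/A'')\cdot\Eul\RHom(A'',E/A')}
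\quad\text{is a polynomial in }u.
\end{equation}
The sum is over the splittings of $\alpha$. Integration over $A'$ is the map $\sub$, and integration over $A''$ uses the virtual class. Such identities can be checked on smooth quasi-projective approximations to the open substacks of finite type.

\section{The presentations}\label{state}

We state the general presentation first, and then its closed form.

\para{Coefficients.}
A family $F$ of sheaves of class $\gamma$ over a complete curve has a \emph{degree} $d\in\Gamma/\bZ\gamma$. It is defined by $\chi(\zeta,d)=-\deg\det\RHom(\zeta,F)$ for all $\zeta$ with $\chi(\zeta,\gamma)=0$. In particular, $\Theta$ has degree $\theta(d)$ on the curve. Fix any character
\[
\Gamma/\bZ\gamma\to\bC(\!(t)\!)^\times,\quad \alpha\mapsto q^\alpha,\qquad\text{with}\quad\ord_tq^\alpha=\theta(\alpha).
\]
For $b\in tH^{\mathrm{even}}(M)[[t]]$, let $QH_b(M)$ be $H^*(M)[[t]]$ with the big quantum product at $b$, curves of degree $d$ being weighted by $q^d$. For $b\in tH^0(M)[[t]]$ this is the small quantum product.

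\para{Commutators.}
Let $\Phi\in tH^{\mathrm{even}}[[t]]$. For $\alpha+\beta=\gamma$, let $\partial_\alpha\Phi\in(H_\alpha\otimes H_\beta)[[t]]$ be the coefficient of $u$ in $\Phi(Ae^u\oplus B)$. For $f\in H_\alpha\otimes H_\beta$ set
\[
\rho_\alpha(f)=\sub_\alpha(f)-q^\alpha\quo_\alpha\bigl(\exp(-\partial_\alpha\Phi)\cdot f\bigr).
\]
We use the same symbol for its image in $H(\!(t)\!)$.

\begin{theorem}[Big quantum cohomology]\label{main}
For each $\Phi$ there are a class $b=b(\Phi)$ and a surjective homomorphism of $\bC[[t]]$-algebras
\[
\kappa:H[[t]]\to QH_b(M)
\]
which agrees with restriction modulo $t$. Its kernel is the $t$-adic closure of the span of the $\rho_\alpha(f)$ with $\theta(\alpha)>0$. Once $t$ is inverted, $\kappa$ kills every $\rho_\alpha(f)$. Every $b\in tH^{\mathrm{even}}(M)[[t]]$ equals $b(\Phi)$ for some $\Phi$.
\end{theorem}

The \emph{anticanonical} weights are $\theta_K(\alpha)=\chi(\gamma,\alpha)-\chi(\alpha,\gamma)$. They need not be generic. Call $\theta$ \emph{monotone} if every bundle in $M$ is $\theta_K$-semi-stable, and those which are not $\theta_K$-stable have codimension at least two.

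\begin{proposition}\label{mono}
If $\theta$ is monotone, then $QH_{b(0)}(M)$ is the small quantum cohomology.
\end{proposition}

\begin{example}
For full flags, the anticanonical weights are equally spaced. Bundles with a subbundle of rank $s$ and class $\alpha$, where $\theta_K(\alpha)=0$, have codimension at least $-\chi(\alpha,\gamma-\alpha)=s(r-s)c/2$, by \eqref{euler}. So all generic weights close to the equally spaced ones are monotone when $(r-1)c>2$.
\end{example}

\para{The closed form.}
We absorb signs into the character $\bq(\alpha)=(-1)^{\chi(\alpha,\gamma)}q^\alpha$ of $\Gamma$. Put $q_{a,i}=\bq(S_{a,i})$ and $\Lambda=\bq(\delta)=\prod_iq_{a,i}$, and define
\begin{equation}\label{wB}
w=Y-\frac\Lambda Y,\qquad
B_{a,j}=\frac Y{Y_{a,j}}\sum_{l=0}^{N_a-1}\ \prod_{i=j}^{j+l-1}\frac{q_{a,i}}{Y_{a,i}Y_{a,i+1}}.
\end{equation}

\begin{theorem}[Toda relations]\label{explicit}
The ring $QH_{b(0)}(M)[t^{-1}]$ is the quotient of $H(\!(t)\!)$ by the closed ideal which expresses that the following series are polynomials in $x$:
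\begin{align}
&Y_{a,i+1}+\frac{q_{a,i}}{Y_{a,i}}, \label{R1}\\
&\bY+\frac\Lambda\bY+\omega\Bigl(cY'-\sum\nolimits_aB_{a,0}Y'_{a,0}\Bigr),\label{R2}\\
&\frac{\bq(\alpha)}{Y_L}+Y_L\,w^{2g-2}\prod\nolimits_aB_{a,j_a}.\label{R3}
\end{align}
In \eqref{R3}, $\alpha$ runs over the classes of line bundles, $(j_a)$ is the type of $\alpha$, and $L$ is the Poincar\'e bundle of $J_\alpha$. In \eqref{R2} and \eqref{R3} we take all K\"unneth components along $\Sigma$ and $J_\alpha$.
\end{theorem}

\section{Hecke symmetry}\label{hecke}

We now define a linear functional on $H[[t]]$ by counting sheaves on $\cC\times\bP^1$, and show that it kills the commutators (Proposition~\ref{trace}).

\para{Quasimaps.}
Let $C$ be a nodal curve of genus $0$. A \emph{quasimap} is a map $C\to\frX$ which lands in $M$ outside finitely many smooth points, the \emph{base points}. We identify it with the corresponding $C$-flat sheaf $F$ on $\cC\times C$.

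\begin{lemma}\label{length}
Let $F$ be a quasimap from $\bP^1$, and $F^\natural$ the map $\bP^1\to M$ which agrees with it generically. Then
\[
d(F)=d(F^\natural)-\sum\nolimits_k[A_k],
\]
where the $A_k$ are proper non-zero subsheaves of the fibres of $F^\natural$ at the base points, at least one for each base point. Hence $\theta(d(F))>0$ unless $F$ is constant, and sections of powers of $\Theta$ on $M$ pull back to regular sections. The quasimaps with $\theta(d)$ bounded form a bounded family.
\end{lemma}

\begin{proof}
Work near a point $y$ with local parameter $s$. Scale the generic isomorphism so that $F$ contains $F^\natural$ but not $s^{-1}F^\natural$. The successive quotients of the filtration $F\cap s^{-k}F^\natural$ of $F$ form a decreasing sequence of proper subsheaves $A_k\subset F^\natural_y$. They all vanish only if $F=F^\natural$ near $y$. This gives the formula. It also shows that the pull-back of $\Theta$ by $F$ is the pull-back by $F^\natural$, twisted by $-\sum\theta(A_k)$ times $y$. Stability gives $\theta(A_k)\le-1$. A bound on $\theta(d)$ therefore bounds $F^\natural$ and the number of non-zero $A_k$. By Grothendieck's lemma it bounds the $A_k$ too.
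\end{proof}

\para{The count.}
Quasimaps of degree $d$ from a parametrised $\bP^1$ form an algebraic space $Q_d$, which is proper by Proposition~\ref{proper} below. It is in fact projective. Indeed, its points are torsion-free parabolic sheaves on $\Sigma\times\bP^1$. A subsheaf of smaller rank has smaller slope on the generic fibre $\Sigma\times\{y\}$, by at least a fixed amount, and its slope for any fixed polarisation is bounded above. So all these sheaves are slope-stable once we add a large multiple of the fibre to the polarisation. Stable parabolic sheaves have a quasi-projective moduli scheme \cite{my}, and $Q_d$ maps to it injectively, hence finitely.

The tangent complex $T_\frX$ lies in degrees $-1,0$. Its pull-back by a quasimap has no cohomology sheaf in degree $-1$, because that sheaf is torsion-free and vanishes generically. So $R\Gamma(C,F^*T_\frX)$ lies in degrees $0,1$ and defines a perfect obstruction theory. With $\tilde\Phi=\int_{\bP^1}F^*\Phi$, put
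\[
\langle h\rangle=\sum\nolimits_dq^d\int_{[Q_d]^{\mathrm{vir}}}\ev_0^*h\cdot\exp\tilde\Phi\ \in\bC[[t]],\qquad h\in H[[t]].
\]

\begin{proposition}\label{trace}
$\langle\rho_\alpha(f)\cdot h\rangle=0$ for all $\alpha$, $f$ and $h$.
\end{proposition}

\begin{proof}
By linearity we may absorb $h$ into $f$. Let $\beta=\gamma-\alpha$, and use evaluation at $0$ to form the projective schemes
\[
\cH=Q_d\times_{\frM_\gamma}\frF_{\alpha,\beta},\qquad\cH'=Q_{d-\alpha}\times_{\frM_\gamma}\frF_{\beta,\alpha}.
\]
A point of $\cH$ is a sheaf $F$ with a sequence $0\to A\to F_0\to B\to0$. Let $\iota$ be the inclusion of the fibre over $0$, and set $F'=\ker(F\to\iota_*B)$. This is a torsion-free sheaf of degree $d+\beta=d-\alpha$, and it comes with a sequence $0\to B\to F'_0\to A\to0$. Its fibre at $0$ has the same line $\ell$ as that of $F$, so a twist by a power of $\cO_{\bP^1}(1)$ makes it a point of $\cH'$. The construction works in families, since $B$ is flat over the base. Performed twice, it gives $F(-1)$. Hence $\cH\cong\cH'$.

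Each of the two fibre products has a perfect obstruction theory, whose virtual class is the refined pull-back of that of $Q_d$ or $Q_{d-\alpha}$. In $K$-theory, the virtual tangent bundles are
\[
\cO-\RHom(F,F)+\RHom(A,B)\qquad\text{and}\qquad\cO-\RHom(F',F')+\RHom(B,A).
\]
They are equal, because $F'=F-\iota_*B$ and
\[
\RHom(F,\iota_*B)=\RHom(A+B,B),\qquad\RHom(\iota_*B,F)=-\RHom(B,A+B),
\]
while $\RHom(\iota_*B,\iota_*B)=0$. By Siebert's formula \cite[Theorem 4.6]{sie}, the virtual class of a projective scheme depends only on the scheme and on the $K$-class of its virtual tangent bundle. The two virtual classes therefore agree.

Finally, $\ch F'=\ch F-[0]\cdot\ch B$ on $\cH\times\cC\times\bP^1$. By Proposition~\ref{free}, $\Phi$ is a function of the Chern character, so $\tilde\Phi(F')=\tilde\Phi(F)-\partial_\beta\Phi$. As $\Phi$ comes from $\frX$, it is unchanged by twisting with line bundles from the base, and $\partial_\beta\Phi=-\partial_\alpha\Phi$. Thus
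\[
\int_{[\cH]^{\mathrm{vir}}}f\exp\tilde\Phi(F)=\int_{[\cH']^{\mathrm{vir}}}\exp(-\partial_\alpha\Phi)\,f\exp\tilde\Phi(F').
\]
Push forward to $Q_d$ and $Q_{d-\alpha}$, multiply by $q^d$ and sum over $d$.
\end{proof}

\section{The adiabatic limit}\label{adiab}

Here we express $\langle\ \rangle$ through Gromov--Witten invariants and prove Theorem~\ref{main}. The scaled curves and the plan of the argument are Woodward's \cite{wood}. We let markings collide, so components of zero scaling in his sense do not occur.

\para{Scaled quasimaps.}
We use nodal curves $C$ of genus $0$ of two kinds. A curve of the \emph{projective} kind has a map of degree one to $\bP^1$. Its \emph{root} is the component which dominates $\bP^1$, and we set $\omega^\circ=\omega_{C/\bP^1}$. A curve of the \emph{affine} kind has a smooth point $\infty$. Its root is the component through $\infty$, and we set $\omega^\circ=\omega_C(2\infty)$. A \emph{leaf} is a component other than the root with just one node.

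A \emph{scaling} is a section $v$ of $(\omega^\circ)^{-1}$. If $C$ is irreducible, this bundle is trivial. Otherwise it has negative degree on the root, degree $1$ on the leaves and degree at most $0$ elsewhere. In that case $v$ vanishes off the leaves, and on each leaf it is an arbitrary translation vector field fixing the node. In the projective kind, pairing $v$ with the differential of $C\to\bP^1$ gives a scalar $\lambda$. It is non-zero exactly when $C$ is irreducible and $v\neq0$.

A \emph{scaled quasimap} consists of a scaled curve, a quasimap from it, and $m$ markings, which need not be distinct. We require the markings and base points to lie where $v\ne0$ and to differ from $\infty$. We also require the automorphism group to be finite. This means that every constant component, except a root of the projective kind, has a marking or has $v=0$ and at least three special points. In degree $d$ we obtain stacks $\cW_{d,m}$ (projective kind) and $\cA_{d,m}$ (affine kind). By Lemma~\ref{length}, they are Deligne--Mumford stacks of finite type.

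\begin{proposition}\label{proper}
The map $\lambda:\cW_{d,m}\to\bA^1$ and the stack $\cA_{d,m}$ are proper.
\end{proposition}

\begin{proof}
We check the valuative criterion over $\bC[[s]]$, allowing finite base change. Cut the generic fibre at its nodes. A component with $v=0$ is a pointed stable map to $M$ or to $M\times\bP^1$, and has a unique limit. So we may assume that the generic fibre is smooth and $v\neq0$.

Choose an affine coordinate $y$ on it. In the affine kind, arrange that $v=\partial_y$ and put $\lambda=1$; in the projective kind, take a general affine coordinate on $\bP^1$. A nodal model is then described by a finite set of closed discs in the $y$-line, one for each component of the special fibre. The set must contain the smallest disc around any two of its members, and the root is the largest disc. The scaling vanishes on components of radius greater than $|\lambda|$, is regular and non-zero in radius $|\lambda|$, and has a pole in smaller radius.

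We also need an extension property. Let $S$ be a regular surface and $j$ the inclusion of the complement of a closed point. Let $F$ be a flat family of sheaves over that complement, with locally free generic fibre. Then $F$ is torsion-free, so $j_*F$ is coherent. It has no local cohomology in degrees $0,1$ along the missing fibre, so regular parameters on $S$ form a regular sequence on it. By the local criterion, $j_*F$ is flat over $S$. Conversely, any flat extension has depth two along that fibre and so equals $j_*F$.

\emph{Existence.} Start with a nodal model on which the rational map to $M$ is regular. Add the disc of radius $|\lambda|$ around each marking, each base point and each disc of smaller radius. Add the smallest disc around each pair, and then delete all discs of radius less than $|\lambda|$. On the resulting model $v$ is regular, and the markings and base points specialise into the allowed locus. The map to $\frX$ is defined outside finitely many points of that locus in the special fibre, and extends over them by the previous paragraph. Finally, contract the constant components which have infinitely many automorphisms.

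\emph{Uniqueness.} By the extension property, it suffices to show that two limits have the same discs. Embed $M$ by $\Theta^k$ with $k\ge2$, and pull back a hyperplane which is general for both limits. By Lemma~\ref{length} we get a divisor $D$ on the generic fibre. In either limit, its closure avoids the nodes, $\infty$ and the constant components. It has degree at least two on each other component, and is reduced where $v=0$. So a disc of radius $|\lambda|$ occurs exactly when it contains a marking or two points of $D$, counted with multiplicity. A larger disc occurs exactly when it is the smallest one containing some two points among $D$ and the markings. The only exception is the root of the projective kind, which always occurs. This description refers only to the generic fibre.
\end{proof}

\para{The special fibre.}
Let $\frS$ be the stack of unmarked scaled curves of the projective kind. The underlying curves form a smooth stack of dimension $0$, and $(\omega^\circ)^{-1}$ has Euler characteristic $1$. So $\frS$ is locally a zero locus of expected dimension $1$. The reducible curves with $k$ leaves and $j$ nodes form a stratum of dimension $k-j\le0$. Equality holds only for \emph{combs}, in which every component other than the root is a leaf. Hence $\frS$ is a local complete intersection of dimension $1$, flat over $\bA^1$. The components of the fibre $\lambda=0$ are the closures of the loci of combs with $k\ge0$ leaves.

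They all have multiplicity one. This is clear for $k=0$. Near a comb with $v\ne0$ on every leaf, $\lambda$ is a unit times the smoothing parameter of any one node. So $\lambda=0$ forces all nodes to persist, and over the stack of combs the scalings form a vector bundle. The same dimension count shows that scaled curves of the affine kind form an irreducible, generically smooth stack of dimension $-1$.

Relative to these stacks, $R\Gamma(C,F^*T_\frX)$ defines virtual classes on $\cW_{d,m}$ and $\cA_{d,m}$ \cite{bf}. Rescaling $v$ is an action of $\Gm$ on $\cA_{d,m}$. Let $\tilde\cA_{d,m}\to\bP^1$ be the associated bundle in which $v$ takes values in the cotangent line of $\bP^1$. Evaluation at $\infty$ maps $\tilde\cA_{d,m}$ to $M\times\bP^1$. Define
\[
k_m(h_1,\dots,h_m)=\sum\nolimits_dq^d\,(\ev_\infty)_*\Bigl(\prod\ev_i^*h_i\cap[\tilde\cA_{d,m}]^{\mathrm{vir}}\Bigr)\in H^*(M\times\bP^1)[[t]].
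\]
As $\cA_{0,0}$ is empty and $\cA_{0,1}=M$, we have $k_0\equiv0$ and $k_1(h)\equiv h|_M$ modulo $t$. Let $p$ be the point class of $\bP^1$, and define $b,b_1$ and $\kappa(h)$ in $H^*(M)[[t]]$ by
\[
b+b_1p=\sum_m\frac{k_m(\Phi,\dots,\Phi)}{m!},\qquad
\kappa(h)\,p=\sum_m\frac{k_{m+1}(h,\Phi,\dots,\Phi)}{m!}\,p .
\]

\begin{proposition}\label{limit}
For $m\ge3$, with the products and the exponential on the right taken in $QH_b(M)$,
\[
\langle h_1\cdots h_m\rangle=\int_M\exp(b_1)\,\kappa(h_1)\cdots\kappa(h_m).
\]
\end{proposition}

\begin{proof}
On $\cW_{d,m+l}$, insert $h_ip$ at the first $m$ markings and $\Phi$ at the others. By Proposition~\ref{proper}, the integrals over the fibres $\lambda=1$ and $\lambda=0$ agree. Sum them with weights $q^d/l!$. The first fibre is $Q_d\times(\bP^1)^{m+l}$, and gives $\langle h_1\cdots h_m\rangle$.

The closure of the $k$-th locus of combs is the image of a finite map of degree $k!$, which attaches $k$ scaled curves of the affine kind to a $k$-pointed curve of the projective kind with $v=0$. Virtual pull-back commutes with specialisation and with push-forward along this map \cite{man}. The nodes map to the smooth variety $M$, so the obstruction theories glue as they do for stable maps. The fibre $\lambda=0$ therefore contributes the integrals over
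\[
\overline{\mathcal M}_{0,k}\bigl(M\times\bP^1,(d_0,1)\bigr)\times_{(M\times\bP^1)^k}\prod\nolimits_{i=1}^k\tilde\cA_{d_i,m_i},
\]
divided by $k!$ and summed over all distributions of the degree and the markings. Since $p^2=0$, the first $m$ markings lie on distinct factors. We obtain
\[
\sum_{d_0,k}\frac{q^{d_0}}{k!}\bigl\langle\kappa(h_1)p,\dots,\kappa(h_m)p,(b+b_1p)^{\otimes k}\bigr\rangle^{M\times\bP^1}_{0,m+k,(d_0,1)}.
\]
The Gromov--Witten classes of a product are the products of those of the factors \cite{beh}. In degree one, the class of $\bP^1$ with $N\ge3$ insertions of $p$ and any number of units is pulled back from the point class of $\overline{\mathcal M}_{0,N}$. By the splitting axiom, it converts the invariants of $M$, summed over the insertions of $b$, into the integral of the $N$-fold product in $QH_b(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Modulo $t$, $\kappa$ is restriction, so it is onto by Proposition~\ref{span}(i). Apply Proposition~\ref{limit} to $(h_1h_2,h_3,h_4)$ and to $(h_1,h_2,h_3,h_4)$. Poincar\'e duality gives $\kappa(h_1h_2)=\kappa(h_1)\kappa(h_2)$. Then $\kappa(1)$ is an idempotent congruent to $1$, so it equals $1$. It follows also that $\ker\kappa$ is the radical of the form $\langle hh'\rangle$. By Proposition~\ref{trace}, $\kappa$ kills the $\rho_\alpha(f)$.

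If $\theta(\alpha)>0$, then $\rho_\alpha(f)\equiv\sub_\alpha(f)$ modulo $t$. By Proposition~\ref{span}(i), any $h\in\ker\kappa$ is therefore a sum of such commutators plus a term $th'$. As $QH_b(M)$ is torsion-free, $h'$ lies in $\ker\kappa$. Iterating gives the stated kernel.

Finally, if $t^k$ divides $\Phi-\Phi'$, then $b(\Phi)-b(\Phi')\equiv(\Phi-\Phi')|_M$ modulo $t^{k+1}$. Hence we can solve for $\Phi$ order by order, given $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
The virtual dimension of $\cA_{d,0}$ is $\dim M-1+\theta_K(d)$. Since $\theta_K$ is positive on simple sheaves, $M$ maps to the projective moduli space of $\theta_K$-semi-stable bundles (\S\ref{stab}). So $\theta_K\ge0$ on curves in $M$, with equality only for curves of strictly $\theta_K$-semi-stable bundles. In Lemma~\ref{length} we have $\theta_K(A_k)\le0$, with equality only if the fibre containing $A_k$ is strictly semi-stable.

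Thus $\theta_K(d)\ge0$ whenever $\cA_{d,0}$ is non-empty. If $\theta_K(d)=0$, then $\ev_\infty$ lands in a subset of codimension two, and the push-forward vanishes. It also vanishes if $\theta_K(d)\ge2$. The remaining terms of $b(0)$ lie in $H^0(M)$.
\end{proof}

\section{Abelianisation}\label{abel}

We now take $\Phi=0$ and prove Theorem~\ref{explicit}. Let $I$ be the ideal of $H_\gamma\otimes\bC(\!(t)\!)$ spanned by all the $\rho_\alpha(f)$. By Theorem~\ref{main}, it suffices to show that $I$ is generated by the negative parts of \eqref{R1}--\eqref{R3}.

Two observations will be used repeatedly. First, $H_\alpha\otimes H_{\gamma-\alpha}$ is generated by $H_\alpha$ as an $H_\gamma$-module, by Proposition~\ref{free} and the additivity of Chern characters. So we need only consider $f\in H_\alpha$. Second, associativity gives, for $f_i\in H_{\alpha_i}$,
\begin{equation}\label{compose}
\rho_{\alpha_1+\alpha_2}(f_1*f_2)=\rho_{\alpha_1}\bigl(f_1\otimes(f_2*1)\bigr)+q^{\alpha_1}\rho_{\alpha_2}\bigl(f_2\otimes(1*f_1)\bigr).
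\end{equation}

\para{Removing a simple sheaf.}
Let $\tau$ be a torsion class with $m_i(\tau)\le0$, let $T$ be its universal sheaf, and let $h\in H_\tau$. For $(x-z)^{-1}\in H_{S_i}[[x^{-1}]]$, we have on $\frM_\gamma$
\begin{equation}\label{peel}
\quo_{S_i+\tau}\bigl((x-z)^{-1}*h\bigr)=Y_i^{-1}\quo_\tau\bigl(h\,Y_i^T\bigr).
\end{equation}
To see this, integrate first over the quotients $S_i$ of $\ker(E\to T)$. By \eqref{simple}, the result is the negative part of $Y_i^T/Y_i$. That is the whole series, since $m_i(\gamma)>0$.

\para{Torsion relations.}
At a marked point of order $N$, let $\tau_l=S_0+\dots+S_{l-1}$ for $0<l<N$. The universal sheaf $T$ of this class is $\sum S_ie^{z_i}$ in $K$-theory. Thus $Y_i^T=(x-z_i)/(x-z_{i-1})$, with the factors for absent $z$'s omitted. Let $\Delta$ be the diagonal class of $\Sigma\times\Sigma$.

\begin{lemma}\label{point}
On any $\frM_\alpha$, the following series is a polynomial in $x$:
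\[
\sub_\delta\Bigl(\frac\Delta{x-z}\Bigr)+(-1)^{\rk\alpha}\,\bY^K
-\omega\sum_{a,l}(-1)^{\chi(\delta-\tau_l,\alpha)}\,Y_{l+1}\cdots Y_N\,\sub_{\tau_l}\Bigl(\frac1{(x-z_0)(x-z_{l-1})}\Bigr).
\]
Here $\bY^K=\bY+\omega\bigl(cY'-Y\sum_aY'_{a,0}/Y_{a,0}\bigr)$.
\end{lemma}

\begin{proof}
Apply \eqref{local} to $1\in H_\delta$ and the family $W=\pi^*\cO_y$, with $u=x$. When $A''=0$, the integrand is $1+\Delta/(x-z)$, which gives the first term.

When $A''=W$, we get $(-1)^{\rk\alpha}Y_{W\otimes K}$ by \eqref{serre}. Twisting $W$ by $\pi^*K_\Sigma(\sum p_a)$ shifts $x$ by $c\omega$. Twisting it by $\cO(-\tilde p_a)$ divides $Y_W$ by $Y_{a,0}(x)/Y_{a,0}(x-\omega)$. So $Y_{W\otimes K}=\bY^K$.

The other subsheaves of $W$ are the terms $U$ of the unique composition series of $\pi^*\cO_{p_a}$, with $W/U$ of class $\tau_l$. Each is a reduced point of the Quot scheme, because $\Sigma\times B\Gm$ is open in $\frM_\delta$. Here $A'=T$ has class $\tau_l$, and
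\[
\Eul\RHom(T,(W/U)e^x)=Y^T_0\cdots Y^T_{l-1}=x-z_{l-1},\qquad
\Eul\RHom(Ue^x,T)=-(x-z_0)^{-1}.
\]
Formula \eqref{serre}, applied to $U$, gives the remaining factor.
\end{proof}

\begin{proposition}\label{torsion}
The ideal $I_0$ generated by the $\rho_\tau(f)$, for torsion classes $\tau$, is generated by the negative parts of \eqref{R1} and \eqref{R2}.
\end{proposition}

\begin{proof}
Use \eqref{compose}, Proposition~\ref{span}(iii),(iv) and induction on the length. They show that $I_0$ is generated by the $\rho_{S_i}(z^k)$ and by $\rho_\delta(H^*(\Sigma)[z])$, and that the former already generate the $\rho_{\tau_l}(f)$. By \eqref{simple}, the $\rho_{S_i}(z^k)$ are, up to sign, the negative coefficients of \eqref{R1}.

Working modulo these, we may replace $\sub_{\tau_l}$ by $q^{\tau_l}\quo_{\tau_l}$ in Lemma~\ref{point}. For $l\ge2$, \eqref{simple} gives $(x-z_{l-1})^{-1}=Y_l^T=(x-z)^{-1}*1$ in $H_{S_{l-1}}*H_{\tau_{l-1}}$. Repeated use of \eqref{peel} yields
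\[
\quo_{\tau_l}\Bigl(\frac1{(x-z_0)(x-z_{l-1})}\Bigr)=\frac{\quo_{S_0}\bigl((x-z)^{-2}\bigr)}{Y_1\cdots Y_{l-1}}=\frac{Y_0'/Y_0}{Y_0\cdots Y_{l-1}}.
\]
By \eqref{wB},
\[
\sum_{0<l<N}q_0\cdots q_{l-1}\,\frac{Y_{l+1}\cdots Y_N}{Y_0\cdots Y_{l-1}}=Y_0B_0-Y.
\]
Hence $(-1)^r\sub_\delta(\Delta/(x-z))$ is congruent to $-[\bY+\omega(cY'-\sum B_{a,0}Y'_{a,0})]_-$.

It remains to see that $\quo_\delta(\Delta/(x-z))=1/\bY$. Composing a quotient $E\to T$ with $T\to\pi^*\pi_!T$ gives a proper map from $\frF_{\gamma-\delta,\delta}$ to the space of non-zero maps $E\to\pi^*\cO_y$ modulo scalars. It is an isomorphism over the surjections, which have relative dimension $r$ over $\frM_\gamma$. The maps with image $U\neq\pi^*\cO_{p_a}$ have relative dimension $\chi(\gamma,U)-1<r$. So the residue formula of \S\ref{residues} applies.
\end{proof}

\para{Rank one relations.}
Let $\alpha$ be the class of a line bundle. For $f\in H^*(J_\alpha)[x]$,
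\begin{equation}\label{quoline}
\quo_\alpha(f)=\Res\int_{J_\alpha}f/Y_L .
\end{equation}
The argument is the one just given. Composition with the natural map $A\to\det A$ sends $\frF_{\gamma-\alpha,\alpha}$ properly to the space of non-zero maps $E\to L$ modulo scalars, isomorphically over the surjections. Suppose that a map has cokernel of class $\tau\ne0$. The effective divisors on $\cC$ of this class form a symmetric power $\Sym^k\Sigma$. Such maps therefore have codimension $\chi(\gamma,\tau)-k$, which is positive because $r\ge2$ and all $m_{a,i}>0$.

Subsheaves are harder, because a line bundle can map into the torsion of $E$.

\begin{lemma}\label{wall}
For $f\in H_\alpha$,
\[
\sub_\alpha(f)=-\sum_{\alpha=\tau+\alpha'}(-1)^{\chi(\alpha',\gamma-\tau)}\Res\int_{J_{\alpha'}}Y_{L\otimes K}\cdot\sub_\tau\Bigl(f(T\oplus Le^x)\,\frac{Y^T_L}{Y^T_{L\otimes K}}\Bigr),
\]
where $\tau$ is a torsion class, possibly zero, and $\alpha'$ is the class of a line bundle.
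\end{lemma}

\begin{proof}
Apply \eqref{local} with a line bundle $W$ for which $\nu=\chi(\alpha,W)>0$. Multiply by $u^{\nu-1}$ and take the residue in $u$; the total is zero. The term with $A''=0$ gives $\sub_\alpha(f)$.

In the other terms, $A'=T$ is a torsion sheaf and $A''=Le^x$. Here $x=u-h$, where $h$ is the hyperplane class on the space of maps $L\to W$. By \S\ref{residues}, such a term contributes
\[
\Res_u\Res_h\int_{J_{\alpha'}}\sub_\tau\left(f(T\oplus Le^x)\,\frac{\Eul\RHom(T,Le^x)}{\Eul\RHom(Le^x,E/T)}\cdot\frac{u^{\nu-1}}{\Eul\RHom(T\oplus Le^x,We^u)}\right).
\]
Residues are invariant under translation, so we may put $u=x+h$ and replace $\Res_u$ by $\Res_x$. Since $-\RHom(T,W)$ is a vector bundle, the last fraction is then a polynomial in $x$ and a Laurent polynomial in $h$. Its leading term in $h$ is $h^{-1}$, so its residue in $h$ is $1$. Now use \eqref{serre}.
\end{proof}

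If $L$ has type $(j_a)$, then $Y^T_L/Y^T_{L\otimes K}=(Y^T)^{-c}\prod_aY^T_{a,j_a}$. We need to integrate this over torsion \emph{quotients}. Write $[j-l,j)$ for the class $S_{j-l}+\dots+S_{j-1}$, where $l$ may exceed $N$.

\begin{lemma}\label{sum}
Let $\tau=\alpha-\alpha'$ be as in Lemma~\ref{wall}, with $\alpha'$ of type $(j_a)$. Let $\varphi\in H_\tau$ be pulled back from the space of effective divisors, and let $\varphi_0$ be its constant term. Then
\[
\quo_\tau\Bigl(\varphi\,(Y^T)^{-c}\prod_aY^T_{a,j_a}\Bigr)=\varphi_0\sum\binom c{l_0}Y^{-l_0}\prod_a\frac{(-1)^{\lfloor l_a/N_a\rfloor}}{Y_{a,j_a-l_a}\cdots Y_{a,j_a-1}},
\]
summed over all $l_0,\dots,l_n\ge0$ with $\tau=l_0\delta+\sum_a[j_a-l_a,j_a)$.
\end{lemma}

\begin{proof}
We remove the factors one at a time. Consider $Y^T_j$, at one marked point. The multiplicities of $\tau$ there are differences of those of two line bundles, the second of type $j$. So either they all vanish, or $m_j(\tau)=-1$. By \eqref{simple}, applied on $\frM_\tau$, we have in these two cases
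\[
Y^T_j=1-(x-z)^{-1}*1,\qquad\text{respectively}\qquad Y^T_j=(x-z)^{-1}*1,
\]
with the product taken in $H_{S_{j-1}}*H_{\tau-S_{j-1}}$. The other factors take the same value on $T$ and on $T/S_{j-1}$, except that $\varphi$ is translated by a fixed divisor. By \eqref{peel}, the Hall product contributes $1/Y_{j-1}$ times an integral of the original form, with $(\tau,j)$ replaced by $(\tau-S_{j-1},j-1)$.

Iterating, we eliminate the factor $Y^T_j$ at the cost of removing a string $[j-l,j)$ from $\tau$. The lengths $l$ which occur are those which leave zero multiplicities at this point. A sign appears whenever the remaining length of the string is a positive multiple of $N$, so $\lfloor l/N\rfloor$ times in all.

After treating each marked point in this way, we are left with integrals $\quo_{k\delta}(\varphi\,(Y^T)^{-c})$. We claim that they equal $\varphi_0\binom ckY^{-k}$, for $\gamma$ and for its translates by multiples of $\delta$. If $c=0$ and $k>0$, the integral vanishes: $\varphi$ comes from $\Sym^k\Sigma$, while $\quo_{k\delta}$ lowers degrees by $rk>k$. For $c>0$, use \eqref{simple} to write one factor as
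\[
1/Y^T=1+1*\bigl(\omega\,(x-z)^{-1}\bigr).
\]
The second summand removes a quotient $\cO_y$ at a fixed point $y$, which changes neither $Y$ nor $Y^T$. By induction and \eqref{simple}, the two summands contribute $\varphi_0\binom{c-1}kY^{-k}$ and $\varphi_0\binom{c-1}{k-1}Y^{-k}$.
\end{proof}

\begin{proposition}\label{line}
Let $f\in H^*(J_\alpha)[x]$, and let $R$ be the series \eqref{R3}. Modulo $I_0$,
\[
\rho_\alpha(f)\equiv-(-1)^{\chi(\alpha,\gamma)}\Res\int_{J_\alpha}fR .
\]
\end{proposition}

\begin{proof}
In Lemma~\ref{wall}, replace $\sub_\tau$ by $q^\tau\quo_\tau$. The class $f(T\oplus Le^x)$ depends on $T$ only through its divisor, so Lemma~\ref{sum} applies. Taking the constant term identifies $J_{\alpha'}$ with $J_\alpha$ by adding a fixed divisor.

From now on, let $L$ and $(j_a)$ refer to $\alpha$, so that the strings become $[j_a,j_a+l_a)$. The factor $Y_{L\otimes K}$ for $\alpha'$ is the one for $\alpha$, divided by $Y^{l_0}$ and by $Y_{a,i+1}$ for each $S_{a,i}$ in the strings. Moreover $\chi(\alpha',\tau)=l_0+\sum_a\lfloor l_a/N_a\rfloor$, which cancels the signs of the strings. Summing over $\tau$, we find
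\[
(-1)^{\chi(\alpha,\gamma)}\sub_\alpha(f)\equiv-\Res\int_{J_\alpha}f\,Y_{L\otimes K}\Bigl(1-\frac\Lambda{Y^2}\Bigr)^c\prod_a\sum_{l\ge0}\ \prod_{i=j_a}^{j_a+l-1}\frac{q_{a,i}}{Y_{a,i}Y_{a,i+1}}.
\]
A full period of the last product is $\Lambda/Y^2$, so the sum over $l$ equals $Y_{a,j_a}B_{a,j_a}/w$. Since $Y_{L\otimes K}=Y_LY^c/\prod_aY_{a,j_a}$, the integrand is $f\,Y_Lw^{c-n}\prod_aB_{a,j_a}$. Combine this with \eqref{quoline}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $I_1$ be the ideal generated by the negative parts of \eqref{R1}--\eqref{R3}. By Propositions~\ref{torsion} and~\ref{line}, $I_0\subset I_1\subset I$.

Suppose that $\alpha$ has rank one. Define the \emph{size} of a homogeneous $f\in H_\alpha\otimes H_{\gamma-\alpha}$ to be $\deg f+\chi(\alpha,\alpha)$. By \eqref{euler}, it is at least $1-g$. We show by induction on the size that $\rho_\alpha(f)\in I_1$. We may assume that $f\in H_\alpha$, as this reduction does not increase the size.

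By Proposition~\ref{span}(ii), $f$ is a sum of products $f_1*f_2$ with $f_1\in H_\tau$ and $\tau\ne0$ a torsion class, plus an element of $H^*(J_\alpha)[x]$ if $\alpha$ is the class of a line bundle. The last term is covered by Proposition~\ref{line}. For the products, \eqref{compose} gives
\[
\rho_\alpha(f_1*f_2)\equiv q^\tau\rho_{\alpha-\tau}\bigl(f_2\otimes(1*f_1)\bigr)\pmod{I_0}.
\]
The size has changed by
\[
\chi(\tau,\alpha-\tau)-\chi(\gamma-\alpha,\tau)+\chi(\alpha-\tau,\alpha-\tau)-\chi(\alpha,\alpha)=-\chi(\gamma,\tau)<0,
\]
which completes the induction.

Classes of higher rank follow from \eqref{compose} and Proposition~\ref{span}(iv), by induction on the rank. Hence $I_1=I$.
\end{proof}

\section{The Toda lattice and the Horn problem}\label{toda}

Let $\bK$ be the algebraic closure of $\bC(\!(t)\!)$, and call its elements of non-negative order \emph{integral}. We describe the \emph{spectrum} of $QH_{b(0)}(M)$, that is, the set of $\bC[[t]]$-algebra homomorphisms to $\bK$. These kill the odd classes. They take integral values, because the ring is finite over $\bC[[t]]$. By Proposition~\ref{free} and Theorem~\ref{explicit}, they are the integral solutions of \eqref{R1}--\eqref{R3} with $c_1(\ell)=0$. The last condition just fixes the freedom to translate $x$.

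\para{The spectral curve.}
At a marked point, \eqref{R1} says that $P_i=Y_i+q_{i-1}/Y_{i-1}$ is a monic polynomial of degree $m_i$. Conversely, any such polynomials determine the $Y_i$, as periodic continued fractions. Set $\psi_0=1$ and $\psi_{i+1}=Y_i\psi_i$ for $i\in\bZ$. Then
\begin{equation}\label{lax}
\psi_{i+1}+q_{i-1}\psi_{i-1}=P_i\psi_i,\qquad\psi_{i+N}=Y\psi_i .
\end{equation}
For a full flag the $P_i$ are linear, and this is the eigenvalue equation of the Lax operator of the periodic Toda lattice. The monodromy of the recurrence has determinant $\Lambda$, so its trace is the polynomial $P=Y+\Lambda/Y$. The trace is thus the same at all marked points. (For $n=0$, \eqref{R2} shows that $P$ is a polynomial.) The affine \emph{spectral curve}
\[
X:\quad Y^2-P(x)Y+\Lambda=0
\]
is irreducible. Let $\cO_X$ be its coordinate ring and $\sigma$ its involution $Y\mapsto\Lambda/Y$. We have $w^2=P^2-4\Lambda$ and $Y'/Y=P'/w$. The $\psi_{a,i}$ are rational functions on $X$, and they span over $\bK[x]$ the fractional ideal
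\[
\cI_a=\bK[x]+\bK[x]\,Y_{a,0}.
\]
The passage from the Lax operator to the class of $\cI_a$ is the usual linearisation of the Toda flows \cite{vmm}.

Let $u_i$ be the polynomial solution of the recurrence with $u_0=0$ and $u_1=1$. Then $u_{i+1}\psi_i-u_i\psi_{i+1}=q_0\cdots q_{i-1}$. Dividing by $\psi_i\psi_{i+1}$ and summing gives $u_N=B_0$, so $B_0$ is a polynomial. Now evaluate $\psi-\psi^\sigma=(Y_0-Y_0^\sigma)u$ at $i=N$. This gives the first identity below for $j=0$, and hence for all $j$ by symmetry. The Wronskian of $\psi$ and $\psi^\sigma$ gives the second:
\begin{equation}\label{norms}
Y_j-Y_j^\sigma=w/B_j,\qquad\psi_j\psi_j^\sigma=q_0\cdots q_{j-1}\,B_j/B_0 .
\end{equation}

\begin{theorem}\label{spec}
The spectrum of $QH_{b(0)}(M)$ consists of the following data, modulo integral translations of $x$. First, monic polynomials $P_{a,i}$ of degrees $m_{a,i}$ and $P$ of degree $r$, with integral coefficients, such that each recurrence \eqref{lax} has trace $P$. Second, a rational function $F$ on $X$ whose expansion at the point $Y\sim x^r$ is monic, of degree $r(1-g)-\chi(\gamma,\cO)$, with integral coefficients. They must satisfy
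\begin{enumerate}\itemsep0ex
\item[(i)] $\bq(\cO)\,FF^\sigma=\prod_aB_{a,0}$;
\item[(ii)] $F\cdot(w,P')^g\cdot\cI_1\cdots\cI_n\subset\cO_X$;
\item[(iii)] $wF'/F-\sum_aB'_{a,0}Y_{a,0}\in\bK[x]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Psi=1/Y_\cO$ and $F=w^{1-g}\Psi$. When the odd classes vanish, Riemann--Roch gives
\[
\bY=Y+\omega\bigl((g-1)Y'-Y\Psi'/\Psi\bigr).
\]
So we may use $\Psi$ in place of the $\omega$-component of $\bY$. Both this change and the passage from the $Y_i$ to the $P_i$ preserve integrality, since the series are monic and the $q_i$ are integral.

Let $L$ be the Poincar\'e bundle of degree zero on $\Sigma$, twisted by $\cO(-ky-\sum j_a\tilde p_a)$ for an unmarked point $y$. With $\vartheta$ the theta class of the Jacobian, Riemann--Roch also gives
\[
1/Y_L=\Psi Z,\qquad Z=Y^k\exp(\vartheta P'/w)\prod\nolimits_a\psi_{a,j_a}.
\]
Set $\Psi^\dagger=w^{2g-2}\prod_aB_{a,0}/(\bq(\cO)\Psi)$. By \eqref{norms}, relation \eqref{R3} says that $\Psi Z+\Psi^\dagger Z^\sigma$ is a polynomial. Its constant term in $\vartheta$, for $j_a=0$ and $k=0,1$, shows that $\Psi$ is a rational function on $X$ and that $\Psi^\dagger=\Psi^\sigma$. This is (i).

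The remaining conditions say that the fractional ideals $\Psi(P'/w)^l\prod\cI_a$, for $0\le l\le g$, have trace in $\bK[x]$. The dual of $\cO_X$ for the trace form is $w^{-1}\cO_X$, so this is (ii).

Lastly, the $\omega$-component of \eqref{R2} says that $w\Psi'/\Psi-cY'+\sum B_{a,0}Y'_{a,0}$ is a polynomial. Both $2Y-w$ and $Y-B_{a,0}Y_{a,0}=\psi_N-u_N\psi_1$ are polynomials. Using their derivatives, we obtain (iii).
\end{proof}

The ideal $(w,P')$ defines the singular locus of $X$. Away from singular curves, the conditions reduce to the group law.

\begin{corollary}\label{smooth}
Suppose that $X$ is smooth and that (i) holds. Then (ii) and (iii) together are equivalent to
\[
\cI_1\cdots\cI_n=F^{-1}\cO_X .
\]
\end{corollary}

\begin{proof}
By \eqref{norms}, the basis $1,Y_0$ of $\cI$ has discriminant $w^2/B_0^2$. So $\cI$ has norm $1/B_0$, and $F\prod\cI_a$ has norm $1$. It lies in $\cO_X$ only if it equals $\cO_X$. This deals with (ii).

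We must show that (iii) follows. The function in (iii) is $\sigma$-invariant, by (i) and \eqref{norms}, so we need only show that it is regular. Fix a point of $X$, and let $k_a$ and $k_a'$ be the pole orders of $Y_{a,0}$ and $Y_{a,0}^\sigma$ there. Then $F$ vanishes to order $\sum k_a$, and $B_{a,0}$ to order $k_a+k_a'$.

Suppose that $w\ne0$ at the point. By \eqref{norms}, one of $k_a,k'_a$ vanishes. If $k_a>0$, then $B'_{a,0}Y_{a,0}$ has the same polar part as $wB'_{a,0}/B_{a,0}$. The poles in (iii) therefore cancel. At a branch point, $k_a=k'_a$, and each term in (iii) has at most a simple pole. An invariant function cannot have a simple pole there.
\end{proof}

By Mehta and Seshadri \cite{ms}, $M$ is the space of unitary representations of the fundamental group of the punctured surface with prescribed conjugacy classes at the punctures. The angles between consecutive eigenvalues at $p_a$ are $2\pi\ord q_{a,i}/\ord\Lambda$. In genus zero, deciding whether $M$ is empty is the multiplicative Horn problem, solved by means of inequalities in \cite{aw,bel}. Since $QH_{b(0)}(M)[t^{-1}]$ has dimension $\dim H^*(M)$, we obtain a criterion of a different kind.

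\begin{corollary}\label{horn}
For generic rational angles, a unitary representation with the prescribed conjugacy classes exists if and only if the equations of Theorem~\ref{spec} have an integral solution.\qed
\end{corollary}
\noindent Speyer \cite{spe} gave a tropical description of the additive Horn problem, using plane curves.

\begin{example}
Take $g=0$, $n=3$, all $N_a=2$, and $\gamma=2[\cO]-\sum_aS_{a,0}$. Write $h_a=q_{a,0}$ and $\varepsilon=\bq(\cO)$. Since $\bq(\gamma)=-1$, we have $\varepsilon^2=-h_1h_2h_3$.

The traces $U_{ijk}$ of $\Psi\psi_{1,i}\psi_{2,j}\psi_{3,k}$, for $i,j,k\in\{0,1\}$, form a cube of polynomials, as in Bhargava's form of Gauss composition \cite{bha}. As $\Psi\sim x^{-2}$, condition (i) and \eqref{norms} determine their leading terms:
\[
U_{111}=x+e,\qquad U_{011}=1,\qquad U_{100}=h_1/\varepsilon,\qquad U_{000}=(x+e')/\varepsilon,
\]
and symmetrically, for some constants $e,e'$. By the same identities, the hyperdeterminant of the cube is $w^2/\varepsilon^2$. Expanding it gives
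\[
P=(x+e)(x+e')-h_1-h_2-h_3,\qquad e-e'=\frac{\Lambda-h_1h_2-h_2h_3-h_3h_1}{\varepsilon}.
\]
Let $v_a=\ord h_a/\ord\Lambda$. Then $e-e'$ is integral exactly when the $v_a$ satisfy the triangle inequalities and $v_1+v_2+v_3\le2$. These are the familiar conditions for three conjugacy classes in $\mathrm{SU}(2)$ to contain elements with product $1$.
\end{example}

\appendix
\section{Background on $\frM_\alpha$}

For $n=0$, Proposition~\ref{free} is due to Heinloth \cite{hei}. Proposition~\ref{span}(i) is a variant of the theorem of Earl and Kirwan \cite{ek}. We use two results of Atiyah and Bott \cite{ab}, extended to the parabolic case in \cite{nit}: the cohomology of a stack of vector bundles is generated by tautological classes, and it surjects onto the cohomology of the semi-stable part.

\begin{proof}[Proof of Proposition \ref{span}]
Parts (i)--(iii) follow from one principle. Suppose that the complement of an open substack $\mathfrak U$ is a union of smooth strata, finitely many in each codimension, ordered so that each is closed in the union of $\mathfrak U$, itself and its predecessors. Suppose that each stratum $Z$ is open in a smooth stack $\bar Z$, proper over the ambient stack, with $\bar Z\setminus Z$ mapping to later strata. Suppose finally that $H^*(\bar Z)\to H^*(Z)$ is onto. The Gysin sequences then show, one stratum at a time, that every class vanishing on $\mathfrak U$ is a sum of push-forwards from the $\bar Z$.

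For (ii), stratify by the class $\tau$ of the torsion subsheaf, and take $\bar Z=\frF_{\tau,\alpha-\tau}$. The stratum is the part where $B$ is locally free. Note that we may lift its classes using only tautological classes of $B$.

For (i), first apply (ii), noting that $\theta(\tau)>0$. Then stratify the vector bundles by Harder--Narasimhan type, and let $\bar Z$ classify all filtrations with graded pieces of the given classes. The first step of such a filtration has $\theta>0$.

For (iii), recall that near $p_a$ a sheaf of class $\delta$ is a representation of the cyclic quiver with a line at each vertex. The complement of $\Sigma\times B\Gm$ is the union of the normal crossing divisors $\frF_{\delta-S_{a,i},S_{a,i}}$, for $i\neq0$, on which the arrow into the vertex $i$ vanishes. Take their intersections as the $\bar Z$. Each stratum is the quotient of $\bA^1$ by a torus, so its cohomology is generated by the Chern classes of the lines.

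In (iv), we can choose $\alpha'$ of the required kind so that the general sheaf of class $\alpha$ has a subsheaf of class $\alpha'$. The general fibre of $\frF_{\alpha',\alpha-\alpha'}\to\frM_\alpha$ is then smooth, projective and non-empty. Some determinant line bundle is ample on it, and a power of its Chern class pushes forward to a non-zero constant. The projection formula finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
Let $A_\alpha\subset H_\alpha$ be the tautological subring. We claim that $H_\tau*A_\beta\subset A_{\tau+\beta}$ for every torsion class $\tau$, and argue by induction on its length. By the additivity of Chern characters, it is enough to treat $\sub_\tau(f)$ for $f\in H_\tau$. If $f$ is a Hall product of classes of shorter length, use associativity. By Proposition~\ref{span}(iii),(iv), this leaves $f\in H_{S_i}$ and $f\in H^*(\Sigma)[z]$. These are covered by \eqref{simple} and Lemma~\ref{point}, whose proofs did not use the present proposition. Taking $\beta=0$ gives $H_\tau=A_\tau$. In positive rank, generation now follows from the proof of Proposition~\ref{span}(ii).

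For independence, replace Chern classes by Chern characters, so that the generators are additive in $E$. Consider the family
\[
T=\pi^*\cO_ye^z\oplus\bigoplus\nolimits_{a,i}S_{a,i}e^{z_{a,i}}.
\]
The generators coming from $\bY$ restrict on the first summand to a basis of $H^{>0}(\Sigma\times B\Gm)$. The others vanish on that summand, and restrict on the second to multiples of $z_{a,i}^k-z_{a,i-1}^k$, for $i\neq0$. So the generators are linearly independent on $T$. It follows that they satisfy no polynomial relation of order at most $m$ on the direct sum of $m$ independent copies of $T$: the top-order part of a relation is detected by its multilinear component. If $\rk\alpha>0$, we can add a fixed sheaf to that sum to reach the class $\alpha$, for every $m$.
\end{proof}

\end{document}
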